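\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Hilbert schemes are simply connected]
{The Hilbert schemes of projective space and their Hilbert function strata are simply connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every non-empty Hilbert scheme of $\mathbb P^n$ is connected, by a theorem of Hartshorne. I show that it is simply connected, for every Hilbert polynomial and in every characteristic. The same holds for the scheme of homogeneous ideals with a given Hilbert function, for the Quot schemes of sums of line bundles and, over $\mathbb C$, for the locus of subschemes with a given Hilbert function.

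The proof shows that, in these Hilbert and Quot schemes, the complement of the lexicographic point is filtered by locally closed sets on which the additive group acts without fixed points. The actions are given by explicit differential operators. It also follows that all Hodge numbers $h^{p,0}$ and $h^{0,p}$ vanish in positive degree, and that the number of points over $\mathbb F_q$ is congruent to $1$ modulo $q$.
\end{abstract}

\maketitle

\section*{Introduction}

The subschemes of $\mathbb P^n$ with a given Hilbert function $u$ form a locally closed subset $\Hilb^u$ of a Hilbert scheme. Answering a question of Le Tuan Hoa, Cioffi proved that the Castelnuovo--Mumford regularity takes on $\Hilb^u$ every value between its minimum and its maximum, the latter being determined by a lex-segment ideal \cite{Cioffi}. This absence of gaps is a numerical companion of the connectedness theorems. Hartshorne proved that Hilbert schemes of $\mathbb P^n$ are connected \cite{Har}, and Mall and Pardue proved the same for the strata $\Hilb^u$ \cite{Mall,Pardue}.

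Few other properties are known to hold for all Hilbert schemes. Their singularities are arbitrary \cite{Vakil}, their components can be irrational \cite{FPS}, and for gradings other than the standard one even connectedness fails \cite{Santos}. The next global question is whether they are simply connected. Horrocks studied fundamental groups through fixed loci of additive group actions, with applications to Hilbert schemes of points \cite{Hor}. Gotzmann proved that the Hilbert schemes of curves in complex projective space are simply connected \cite{Got}. I know of no such result for general Hilbert polynomials of degree at least two.

Here the question is answered in all dimensions. Let $\cQ$ be any one of the following, assumed non-empty: a Hilbert scheme $\Hilb^{p(z)}(\mathbb P^n)$; the scheme of homogeneous ideals with a given Hilbert function; a Quot scheme of a direct sum of line bundles on $\mathbb P^n$; the scheme of submodules of a graded free module with a given Hilbert function. Then the following hold (see Corollary~\ref{cor:main} and Theorem~\ref{th:strata}).
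\begin{itemize}
\item[(A)] $\cQ$ is simply connected. This holds for the classical topology over $\mathbb C$, and for the \'etale topology over every algebraically closed field.
\item[(B)] Over $\mathbb C$, every non-empty stratum $\Hilb^u$ is simply connected. So is its locus of arithmetically Cohen--Macaulay schemes of positive codimension, when non-empty.
\item[(C)] For $i>0$, the mixed Hodge structure $H^i(\cQ(\mathbb C),\mathbb Q)$ has only types $(p,q)$ with $p,q\geq 1$. Over a finite field, $\#\cQ(\mathbb F_q)\equiv 1 \pmod q$.
\end{itemize}
All three come from one structural statement (see Theorem~\ref{th:main}).
\begin{itemize}
\item[(D)] There is a chain of closed subsets $Y_0\subset Y_1\subset\dots\subset Y_m=\cQ$, in which $Y_0$ is the lexicographic point, such that the additive group acts without fixed points on every $Y_i\setminus Y_{i-1}$.
\end{itemize}

The proofs of connectedness in \cite{Har,Pardue,Reeves,Mall,PS} join one ideal at a time to the lex-segment ideal. The closest to the present one is that of Peeva and Stillman \cite{PS}, who move a Borel-fixed ideal towards the lex-segment ideal by a Gr\"obner deformation. To control loops, however, all ideals must be moved coherently, not only the monomial ones.

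I first stratify by the initial ideal with respect to one variable, in the manner of Bia\l ynicki-Birula \cite{BB}. The new step is Proposition~\ref{prop:ideals}. It says that where no linear change of coordinates moves the initial ideal, a suitable operator of higher order does, and that this operator carries \emph{every} ideal with that initial ideal to another ideal. The use of additive group actions to control coverings is the idea of Horrocks, although the actions used here exist only stratum by stratum. The argument does not use the connectedness theorems, and so it proves them again.

Section~\ref{sec:collapse} derives the topological consequences of a chain as in (D). Section~\ref{sec:main} constructs the chain. Section~\ref{sec:strata} treats the strata $\Hilb^u$ and works out an example.

\section{Preliminaries}

Let $K$ be an algebraically closed field of any characteristic. A \emph{variety} is a reduced separated scheme of finite type over $K$, possibly reducible. Nilpotents play no role in (A)--(D), so all parameter spaces are given their reduced structure. The additive group is denoted by $\Ga$.

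Let $S=K[x_0,\dots,x_n]$ with the standard grading, and let
\[
F=Se_1\oplus\dots\oplus Se_r,\qquad \deg e_j=d_j,\qquad d_1\leq\dots\leq d_r .
\]
For a function $h:\mathbb Z\to\mathbb N$, let $\cQ(F,h)$ be the set of graded submodules $M\subseteq F$ with $\dim_K(F/M)_t=h(t)$ for all $t$. For $F=S$ I write $\cH_S(h)$; the unit ideal is allowed.

Only finitely many monomial submodules belong to $\cQ(F,h)$, by \cite{Mac}. Hence all members of $\cQ(F,h)$ are generated in degrees at most some $T$. For $T$ large, the map $M\mapsto (M_t)_{t\leq T}$ identifies $\cQ(F,h)$ with a closed subset of a product of Grassmannians, defined over the prime field. This projective variety is the reduction of the graded Hilbert or Quot scheme \cite{HS,Pardue}. For every $t$, the spaces $M_t$ form a vector bundle on it.

A submodule is \emph{lexicographic} if in each degree it is spanned by the largest terms for the lexicographic order with $e_1>\dots>e_r$ and $x_0>\dots>x_n$, the basis vectors being compared first.

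\begin{remark}\label{rem:groth}
Grothendieck's schemes are special cases. Let $n\geq1$ and consider the subsheaves $\mathcal N\subseteq\widetilde F$ whose quotient has Hilbert polynomial $p(z)$. Choose $\varrho\geq d_r$ such that all of them are $\varrho$-regular. Put $h(t)=\dim F_t$ for $t<\varrho$ and $h(t)=p(t)$ for $t\geq\varrho$. Then $\mathcal N\mapsto\bigoplus_{t\geq\varrho}H^0(\mathcal N(t))$ identifies the reduced Quot scheme with $\cQ(F,h)$. For $F=S$ this is the Hilbert scheme.
\end{remark}

The Hasse derivatives $D^\alpha$ on a polynomial ring are defined by $g(x+z)=\sum_\alpha (D^\alpha g)(x)z^\alpha$. If $\varepsilon_i$ is the $i$-th unit vector, then
\begin{equation}\label{eq:leibniz}
D^\alpha(x_ig)=x_iD^\alpha g+D^{\alpha-\varepsilon_i}g,
\end{equation}
where the last term is $0$ if $\alpha_i=0$. If $g$ is a form of degree $|\alpha|$, then $D^\alpha g$ is the coefficient of $x^\alpha$ in $g$. So every non-zero form has a Hasse derivative which is a non-zero constant.

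\section{Collapses and some consequences}\label{sec:collapse}

\begin{definition}
A variety $Y$ \emph{collapses onto} a closed subset $Z$ if there is a chain of closed subsets $Z=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_m=Y$ such that every $Y_i\setminus Y_{i-1}$ carries an algebraic action of $\Ga$ without fixed points.
\end{definition}

The actions on different pieces need not be related, nor extend to the closures.

\begin{remark}\label{rem:collapse}
The relation is transitive. If $Y$ collapses onto $Z$, then $Y\times Y'$ collapses onto $Z\times Y'$. Thus a finite product of varieties that collapse onto points collapses onto a point.

If $Y$ is projective and non-empty, then $Z$ is non-empty. Otherwise $\Ga$ would act without fixed points on the first non-empty $Y_i$, which is projective, against Borel's fixed point theorem.
\end{remark}

\begin{proposition}\label{prop:top}
Let $Y$ be a projective variety that collapses onto a point $y$.
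\begin{itemize}
\item[(i)] $Y$ is connected and every finite \'etale covering of $Y$ is trivial. If $K=\mathbb C$, then $Y(\mathbb C)$ is simply connected.
\item[(ii)] If $K=\mathbb C$ and $i>0$, then $H^i(Y(\mathbb C),\mathbb Q)$ has only Hodge types $(p,q)$ with $p,q\geq1$.
\item[(iii)] If $Y$, the chain and the actions are defined over $\mathbb F_q$, then $\#Y(\mathbb F_q)\equiv1\pmod q$.
\end{itemize}
\end{proposition}

\begin{proof}
Every orbit is the quotient of $\Ga$ by a finite subgroup scheme, hence is isomorphic to $\mathbb A^1$. For (i) and (ii), I refine the chain by Rosenlicht's theorem on generic quotients \cite{Ros} and Noetherian induction. Then every piece $W=Y_i\setminus Y_{i-1}$ has a morphism $\pi:W\to B$ whose fibers are, as sets, the orbits. In characteristic zero the actions are free. Since $\Ga$-torsors over affine varieties are trivial, one can then arrange that $W\cong B\times\mathbb A^1$.

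(i) The classical and the \'etale cases are treated together. In the first, let $\Lambda=\mathbb Z$. In the second, let $\Lambda=\mathbb Z/\ell$ with $\ell$ a prime different from the characteristic. Let $f:E\to Y$ be a covering, finite in the \'etale case, and let $\cL=f_*\Lambda$. This is a locally constant sheaf.

The inclusion of an orbit $O\cong\mathbb A^1$ in $Y$ extends to a morphism $\mathbb P^1\to Y$. So $\cL$ is constant on $O$, and $H^k_c(O,\cL)=0$ for $k\leq1$. By base change, $R^k\pi_!\cL=0$ for $k\leq1$, whence $H^k_c(W,\cL)=0$ for $k\leq 1$. The long exact sequences of the chain give
\[
H^0_c(Y\setminus\{y\},\cL)=H^1_c(Y\setminus\{y\},\cL)=0 .
\]
Therefore $H^0(Y,\cL)\to\cL_y$ is bijective. In other words, every $\Lambda$-valued function on $f^{-1}(y)$ extends uniquely to a locally constant function on $E$. Thus each connected component of $E$ meets $f^{-1}(y)$ in exactly one point. For $E=Y$ this says that $Y$ is connected. In general it says that $f$ is trivial.

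(ii) One has $H^k_c(B\times\mathbb A^1)=H^{k-2}_c(B)(-1)$, and $H^{k-2}_c(B)$ has only types with $p,q\geq0$ \cite{Del}. The long exact sequences of the chain are sequences of mixed Hodge structures. So $H^i_c(Y\setminus\{y\})$ has only types with $p,q\geq1$, and for $i>0$ it surjects onto $H^i(Y)$.

(iii) The orbit of an $\mathbb F_q$-point is isomorphic to $\mathbb A^1$ over $\mathbb F_q$, so it has exactly $q$ rational points. These orbits partition $Y(\mathbb F_q)\setminus\{y\}$.
\end{proof}

\section{From compressed submodules to the main result}\label{sec:main}

Two filtrations $F=F^0\supseteq F^1\supseteq\cdots$ will be used:
\begin{itemize}
\item[(a)] $F=S$, $n\geq1$, and $F^j=x_0^jS$;
\item[(b)] $r\geq2$, $F^1=Se_1$, and $F^2=0$.
\end{itemize}
In both cases $\gr F$ is identified with $F$. A submodule $M\in\cQ(F,h)$ has the initial submodule
\[
\gr M=\bigoplus_j (M\cap F^j)/(M\cap F^{j+1})\in\cQ(F,h).
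\]

\begin{definition}
The \emph{type} of $M$ is the function $(t,j)\mapsto\dim(M_t\cap F^j)$. The submodule $M$ is \emph{compressed} if, for all $t$ and $j$, either $M_t\subseteq F^j_t$ or $F^j_t\subseteq M_t$.
\end{definition}

The type of $M$ is that of $\gr M$, and also that of a monomial initial submodule of $\gr M$. So only finitely many types occur in $\cQ(F,h)$. The submodule $M$ is compressed exactly when each $\dim(M_t\cap F^j)$ takes the largest conceivable value $\min\{\dim M_t,\dim F^j_t\}$. Hence the compressed submodules have a single type and form a closed subset $\cQ^{c}$.

\begin{definition}
A \emph{test} for a type is a pair $(C,\rho)$. Here $C$ is a condition on $\gr M$ that is closed among the submodules of that type. And $\rho$ is an algebraic action of $\Ga$ on $F$ by degree-preserving $K$-linear maps which preserve the filtration and induce the identity on $\gr F$.

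A finite sequence of tests $(C_1,\rho_1),\dots,(C_m,\rho_m)$ is \emph{complete} if every $M$ of that type violates some $C_\nu$ and, for the first such $\nu$, the subspaces $\rho_\nu(a)M$, $a\in K$, are all submodules and are not all equal to $M$.
\end{definition}

\begin{lemma}\label{lem:tests}
If every non-compressed type has a complete sequence of tests, then $\cQ(F,h)$ collapses onto $\cQ^c$.
\end{lemma}

\begin{proof}
The numbers $\dim(M_t\cap F^j)$ are upper semicontinuous. List the types so that a pointwise larger type comes earlier. The compressed type, if it occurs, comes first, and the submodules whose type lies in an initial segment of the list form a closed set.

Fix a non-compressed type. Let $Z_0$ be the locally closed set of submodules of this type, and let $Y$ be the closed set of those of earlier types. On $Z_0$ the map $M\mapsto\gr M$ is a morphism. Let $Z_\nu\subseteq Z_0$ be the closed subset where $C_1,\dots,C_\nu$ hold, so that $Z_m=\emptyset$. The sets
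\[
Y=Y\cup Z_m\subseteq Y\cup Z_{m-1}\subseteq\dots\subseteq Y\cup Z_0
\]
are closed in $\cQ(F,h)$.

For $M\in Z_{\nu-1}\setminus Z_\nu$, the subspace $\rho_\nu(a)M$ is a submodule with the same initial submodule as $M$. So it lies again in $Z_{\nu-1}\setminus Z_\nu$. Thus the action of $\rho_\nu$ on the product of Grassmannians restricts to $Z_{\nu-1}\setminus Z_\nu$, and there it has no fixed points.
\end{proof}

Most of the actions will not be $S$-linear or multiplicative. The next lemma explains why they still produce submodules. Write $[x_i,\theta]f=x_i\theta(f)-\theta(x_if)$.

\begin{lemma}\label{lem:theta}
Let $\theta$ be a degree-preserving $K$-linear endomorphism of $F$ with $\theta^2=0$, and let $M$ be a graded submodule such that
\[
[x_i,\theta]M\subseteq M\cap\ker\theta\qquad\text{for } i=0,\dots,n .
\]
Then $(1+a\theta)M$ is a submodule for every $a\in K$. If $\theta(M)\not\subseteq M$, it differs from $M$ for every $a\neq0$.
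\end{lemma}

\begin{proof}
For $f\in M$ one has $x_i(1+a\theta)f=(1+a\theta)\big(x_if+a[x_i,\theta]f\big)$, since $\theta$ kills $[x_i,\theta]f$. The second assertion is clear.
\end{proof}

The following proposition is the heart of the paper. In case (a), put $x=x_0$ and $S'=K[x_1,\dots,x_n]$. Write $f=\sum_j x^jf_j$ with $f_j\in S'$. For a homogeneous ideal $I$,
\[
\gr I=\bigoplus_{j\geq 0} x^jI^{[j]},\qquad I^{[j]}=\{f_j : f\in I\cap x^jS\},
\]
where $I^{[0]}\subseteq I^{[1]}\subseteq\cdots$ are homogeneous ideals of $S'$.

\begin{proposition}\label{prop:ideals}
In case (a), every non-compressed type has a complete sequence of tests.
\end{proposition}

\begin{proof}
All Hasse derivatives in this proof are taken in $x_1,\dots,x_n$.

\emph{Step 1: linear changes of coordinates.}
For $1\leq i\leq n$, let $\sigma_i(a)$ be the automorphism of $S$ with $x_i\mapsto x_i+ax$ that fixes the other variables. It induces the identity on $\gr S$ and carries ideals to ideals. The $i$-th test has the action $\sigma_i$ and the condition that $\gr I$ is fixed by $\sigma_i$.

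Since $\sigma_i(a)f=\sum_\nu a^\nu x^\nu D^{\nu\varepsilon_i}f$, an ideal is fixed by $\sigma_i$ exactly when it is stable under all the operators $x^\nu D^{\nu\varepsilon_i}$. This property passes from $I$ to $\gr I$. Hence an ideal that violates the $i$-th condition is moved by $\sigma_i$.

If no ideal of the given type satisfies all $n$ conditions, the proof is finished. From now on, $I$ is an ideal of the given type that satisfies them all. Then
\begin{equation}\label{eq:stable}
D^\alpha I^{[j]}\subseteq I^{[j+|\alpha|]}\qquad\text{for all } j \text{ and } \alpha .
\end{equation}

\emph{Step 2: choice of two layers.}
For each $t$ with $I_t\neq0$, let $b_t$ be the largest $j$ with $I_t\subseteq x^jS$, and let $c_t$ be the least $j$ with $(x^jS)_t\subseteq I$. These numbers depend only on the type.

If $I_t\neq0$, then \eqref{eq:stable}, applied with a derivative which is a non-zero constant, gives $1\in I^{[t]}$. This means that $x^t\in I$, so $c_t\leq t$. Multiplying $(x^{c_t}S)_t$ by $S_1$ then gives $c_{t+1}\leq c_t$.

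As $I$ is not compressed, there is a least degree $t_0$ with $I_{t_0}\neq0$ and $c_{t_0}\geq b_{t_0}+2$. Put $\tau=c_{t_0}-1$. The degrees $t\geq t_0$ with $c_t=\tau+1$ form an interval $[t_0,e]$, where $e=\infty$ is allowed. Let $b$ be the minimum of $b_t$ on this interval, so that $b<\tau$. Let $s\leq e$ be the least degree such that $I_s\not\subseteq x^{b+1}S$.

One has $s\geq t_0$. Indeed, $s<t_0$ would give $c_s\geq\tau+1\geq b+2\geq b_s+2$, against the choice of $t_0$. So $b_s=b$ and $c_s=\tau+1\leq s$. To summarize:
\begin{align}
&I_t\subseteq x^{b+1}S && \text{for } t<s, \label{eq:low}\\
&(x^{\tau+1}S)_t\subseteq I_t\subseteq x^bS && \text{for } s\leq t\leq e, \label{eq:mid}\\
&(x^{\tau}S)_t\subseteq I_t && \text{for } t>e. \label{eq:high}
\end{align}
Moreover,
\begin{equation}\label{eq:nonzero}
I^{[b]}_{s-b}\neq0,\qquad I^{[\tau]}_{s-\tau}\neq S'_{s-\tau}.
\end{equation}
The numbers $b,\tau,s,e$ depend only on the type.

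\emph{Step 3: the remaining tests.}
Consider the triples $(k,\alpha,\mu)$ in which $1\leq k\leq s-\tau$, $|\alpha|=\tau-b+k$, and $\mu$ is a monomial of $S'$ of degree $k$. List them in an order in which $k$ does not decrease. To such a triple attach the closed condition
\begin{equation}\label{eq:cond}
\mu\, D^\alpha I^{[b]}\subseteq I^{[\tau]}
\end{equation}
and the action $1+a\theta$, where
\[
\theta(f)=x^\tau\mu\, D^\alpha f_b .
\]
The operator $\theta$ preserves degrees, kills $x^{b+1}S$, and has image in $x^\tau S\subseteq x^{b+1}S$. Hence $\theta^2=0$, and $1+a\theta$ induces the identity on $\gr S$. So this is a test.

Some condition \eqref{eq:cond} is violated. By \eqref{eq:nonzero}, there are a form $g\in I^{[b]}$ of degree $s-b$ and an $\alpha$ with $|\alpha|=s-b$ such that $D^\alpha g$ is a non-zero constant. There is also a monomial $\mu\notin I^{[\tau]}$ of degree $s-\tau$. These give a violation with $k=s-\tau$.

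\emph{Step 4: the first violated test.}
Let $(k,\alpha,\mu)$ be the first triple for which \eqref{eq:cond} fails. Then
\begin{equation}\label{eq:minimal}
\mu\, D^{\alpha-\varepsilon_i}I^{[b]}\subseteq I^{[\tau]}\qquad\text{whenever }\alpha_i>0 .
\end{equation}
To see this, write $\mu$ as a variable times a monomial $\mu'$ of degree $k-1$. If $k>1$, use the earlier triple $(k-1,\alpha-\varepsilon_i,\mu')$. If $k=1$, use \eqref{eq:stable}.

I check the hypothesis of Lemma~\ref{lem:theta}. Let $f\in I_t$ and $0\leq i\leq n$. The element $[x_i,\theta]f$ has degree $t+1$ and lies in $x^\tau S\subseteq\ker\theta$. It remains to see that it lies in $I$.
\begin{itemize}
\item If $t<s$, then $f$ and $x_if$ are killed by $\theta$ because of \eqref{eq:low}. So $[x_i,\theta]f=0$.
\item If $t+1>e$, the claim follows from \eqref{eq:high}.
\item If $s\leq t<e$, then $f\in x^bS$ and $f_b\in I^{[b]}$ by \eqref{eq:mid}. For $i=0$ one has $\theta(xf)=0$, so $[x,\theta]f=x\theta(f)\in(x^{\tau+1}S)_{t+1}\subseteq I$. For $i\geq1$, \eqref{eq:leibniz} and \eqref{eq:minimal} give
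\[
[x_i,\theta]f=-x^\tau\mu\,D^{\alpha-\varepsilon_i}f_b\in x^\tau I^{[\tau]}\subseteq I+x^{\tau+1}S .
\]
By \eqref{eq:mid} in degree $t+1$, this element lies in $I$.
\end{itemize}
So all the subspaces $(1+a\theta)I$ are ideals.

Finally, since \eqref{eq:cond} fails, there is $f\in I\cap x^bS$ with $\mu D^\alpha f_b\notin I^{[\tau]}$. Then $\theta(f)\notin I$, so $I$ is moved.
\end{proof}

The case of modules is simpler. In case (b), put $F'=Se_2\oplus\dots\oplus Se_r$ and let $p_j:F\to S$ be the $j$-th coordinate. Then $\gr M=Ne_1\oplus M'$, where $Ne_1=M\cap Se_1$ and $M'$ is the projection of $M$ to $F'$.

\begin{proposition}\label{prop:modules}
In case (b), every non-compressed type has a complete sequence of tests.
\end{proposition}

\begin{proof}
Here the derivatives are taken in all the variables. There is a degree $t$, depending only on the type, with $M'_t\neq0$ and $N_{t-d_1}\neq S_{t-d_1}$.

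Consider the triples $(j,\alpha,\mu)$ in which $2\leq j\leq r$, $|\alpha|\leq t-d_j$, and $\mu$ is a monomial of degree $|\alpha|+d_j-d_1$. List them in an order in which $|\alpha|$ does not decrease. Attach to each triple the condition $\mu D^\alpha p_j(M')\subseteq N$ and the action $1+a\theta$, where
\[
\theta(f)=\mu\,D^\alpha(p_jf)\,e_1 .
\]
The operator $\theta$ preserves degrees, kills $Se_1$, and has image in $Se_1$. So this is a test.

Some condition is violated. Indeed, take $f\in M'_t$ and $j$ with $p_jf\neq0$, then $\alpha$ such that $D^\alpha(p_jf)$ is a non-zero constant, and a monomial $\mu\notin N$ of degree $t-d_1$.

Let $(j,\alpha,\mu)$ be the first triple whose condition fails, so that $\theta(M)\not\subseteq M$. For $f\in M$, \eqref{eq:leibniz} gives $[x_i,\theta]f=-\mu D^{\alpha-\varepsilon_i}(p_jf)e_1$. This is $0$ if $\alpha_i=0$. Otherwise $\deg\mu\geq1$, and an earlier triple shows that it lies in $Ne_1\subseteq M\cap\ker\theta$. Now apply Lemma~\ref{lem:theta}.
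\end{proof}

\begin{lemma}\label{lem:product}
Assume that $\cQ^c$ is non-empty. In case (a), it is a finite product of varieties $\cH_{S'}(h_j)$. In case (b), it is a product $\cH_S(h_1)\times\cQ(F',h')$.
\end{lemma}

\begin{proof}
A compressed submodule equals its initial submodule, and the Hilbert functions of its layers are determined by $h$. Conversely, a direct sum of layers with these Hilbert functions is a compressed graded subspace of $F$. In case (b), it is always a submodule, and the claim follows.

In case (a), given ideals $I_j\in\cH_{S'}(h_j)$, the sum $\bigoplus x^jI_j$ is an ideal provided that $I_j\subseteq I_{j+1}$ for all $j$. I show that these inclusions are automatic. Fix $J\in\cQ^c$ and suppose that $J^{[j]}_v\neq0$. If $v=0$, then $J^{[j]}=S'$, and so $J^{[j+1]}=S'$. If $v\geq1$, then $J_{v+j}\not\subseteq x^{j+1}S$. By compression $J^{[j+1]}_{v-1}=S'_{v-1}$, and so $J^{[j+1]}_v=S'_v$. Thus, for all $j$ and $v$, either $J^{[j]}_v=0$ or $J^{[j+1]}_v=S'_v$. This depends only on the functions $h_j$, so it holds for the $I_j$ and gives $I_j\subseteq I_{j+1}$.

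The product is finite. If $J=0$, all the factors are points. If $J_t\neq0$, then $x^t\in J$ by compression, and the factors with $j\geq t$ are points.
\end{proof}

\begin{theorem}\label{th:main} {\rm (Main Result)}
If $\cQ(F,h)$ is non-empty, then it contains a lexicographic submodule and collapses onto that point. The chain and the actions are defined over the prime field.
\end{theorem}

\begin{proof}
First let $F=S$ and use induction on $n$. For $n=0$ the variety is a point. For $n\geq1$, it collapses onto $\cQ^c$ by Proposition~\ref{prop:ideals} and Lemma~\ref{lem:tests}. By Remark~\ref{rem:collapse}, $\cQ^c$ is non-empty. By Lemma~\ref{lem:product}, the inductive hypothesis and Remark~\ref{rem:collapse}, $\cQ^c$ collapses onto the compressed ideal whose layers are lexicographic. That ideal is lexicographic.

This settles the case $r=1$, up to a shift of degrees. For $r\geq2$, argue in the same way by induction on $r$, using Proposition~\ref{prop:modules}. All the types, conditions and operators that were used are defined over the prime field.
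\end{proof}

\begin{corollary}\label{cor:main} {\rm (Hilbert and Quot schemes)}
Let $\cQ$ be a non-empty variety $\cQ(F,h)$. In particular, $\cQ$ may be any Hilbert scheme of $\mathbb P^n$, or any Quot scheme of a direct sum of line bundles on $\mathbb P^n$. Then statements {\rm (A)} and {\rm (C)} hold for $\cQ$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{th:main}, Proposition~\ref{prop:top} and Remark~\ref{rem:groth}.
\end{proof}

For instance, the number of homogeneous ideals of $\mathbb F_q[x_0,\dots,x_n]$ with a given Hilbert function is either $0$ or congruent to $1$ modulo $q$. Over $\mathbb C$, the group $H^2(\cQ,\mathbb Q)$ is pure of type $(1,1)$, since its weights are at most $2$. Simple connectedness also restricts the way in which components can meet.

\begin{corollary}
Let $Y$ be an irreducible component of $\cQ$, and let $Y'$ be a connected component of the union of the other irreducible components. Then $Y\cap Y'$ is connected.
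\end{corollary}

\begin{proof}
Let $Y''$ be the union of the irreducible components not contained in $Y'$. Since $\cQ$ is connected, $Y''$ is connected. Moreover $Y''\cap Y'=Y\cap Y'$. Apply the Mayer--Vietoris sequence to $\cQ=Y'\cup Y''$ and use $H^1(\cQ,\mathbb Z/\ell)=0$.
\end{proof}

\section{Schemes with a given Hilbert function and an explicit example}\label{sec:strata}

In this section $K=\mathbb C$. The map $X\mapsto I(X)$ identifies $\Hilb^u$ with the set of $I\in\cH_S(u)$ such that $S/I$ has positive depth. This set is not projective in general, but its fundamental group is controlled by a projective one. Statement (B) is contained in the next theorem, with $k=1$ and with $k=\dim X+1$.

\begin{theorem}\label{th:strata}
For $1\leq k\leq n$, the locus
\[
\mathcal D=\{I\in\cH_S(u): I\neq S,\ \operatorname{depth}S/I\geq k\}
\]
is either empty or simply connected.
\end{theorem}

\begin{proof}
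Assume that $\mathcal D\neq\emptyset$. Let $G$ be the Grassmannian of $k$-dimensional subspaces of $S_1$. Let $\Gamma\subseteq\cH_S(u)\times G$ be the set of pairs $(I,V)$ such that a basis of $V$ is a regular sequence on $S/I$. Being a regular sequence is an open condition in a flat family \cite[11.3.8]{EGA}, so $\Gamma$ is open.

The projection $\Gamma\to\mathcal D$ is therefore open and surjective. Its fibers are non-empty Zariski open subsets of $G$, so they are connected. Hence a connected covering of $\mathcal D$ pulls back to a connected covering of $\Gamma$, and it suffices to prove that $\Gamma$ is simply connected.

The projection $\Gamma\to G$ is $\mathrm{GL}_{n+1}$-equivariant. So it is a fiber bundle over a simply connected base. Let $\Gamma_V$ be its fiber over $V=\langle x_{n-k+1},\dots,x_n\rangle$, and put $\bar S=K[x_0,\dots,x_{n-k}]$. For $I\in\Gamma_V$, let $\bar I\subset\bar S$ be the reduction of $I$ modulo $V$. It belongs to $\cH_{\bar S}(\Delta^ku)$, where $\Delta$ denotes the first difference.

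The ideal of lowest order forms of $I$ with respect to $V$ contains $\bar IS$ and has the same Hilbert function as $\bar IS$. So the two are equal. In particular, the numbers $\dim(I_t\cap V^jS)$ are constant on $\Gamma_V$. Consequently, the action of $\mathbb C^*$ that rescales the variables in $V$ extends to a morphism $\mathbb A^1\times\Gamma_V\to\Gamma_V$, sending $(0,I)$ to $\bar IS$. This is a deformation retraction of $\Gamma_V$ onto a copy of $\cH_{\bar S}(\Delta^ku)$, which is simply connected by Corollary~\ref{cor:main}. So $\Gamma_V$ and $\Gamma$ are simply connected.
\end{proof}

\begin{example}
Let $n=3$ and $u(t)=3t+1$, the Hilbert function of a twisted cubic. Start from
\[
I=(x_0^2,\,x_0x_1,\,x_1^2),
\]
which is fixed by all the $\sigma_i$. In the notation of Proposition~\ref{prop:ideals}, $b=0$, $\tau=1$, $s=2$, $I^{[0]}=(x_1^2)$ and $I^{[1]}=(x_1)$. With the monomials listed lexicographically, the first violated test has $\theta(f)=x_0x_2D^{2\varepsilon_1}f_0$. The orbit of $I$ consists of the ideals $(x_0^2,x_0x_1,x_1^2+ax_0x_2)$. Its limit for $a\to\infty$ is
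\[
I'=(x_0^2,\,x_0x_1,\,x_0x_2,\,x_1^3).
\]
For $I'$ one finds $b=0$, $\tau=1$ and $s=3$. All the conditions with $k=1$ hold, and the first violated test has $\theta(f)=x_0x_3^2D^{3\varepsilon_1}f_0$. The orbit consists of the ideals $(x_0^2,x_0x_1,x_0x_2,x_1^3+ax_0x_3^2)$. Its limit is the lex-segment ideal
\[
L=(x_0^2,\,x_0x_1,\,x_0x_2,\,x_0x_3^2,\,x_1^4,\,x_1^3x_2).
\]
The ideals $I$, $I'$ and $L$ have regularities $2$, $3$ and $4$. So they run through the whole interval of regularities that \cite{Cioffi} attaches to this Hilbert function.
\end{example}

The example shows that the regularity can increase in the limit of an orbit. For this reason the method does not apply to the open loci where the regularity is at most a given integer, and I do not know whether these loci are simply connected.

\begin{thebibliography}{99}

\bibitem{BB}
A.~Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. (2) \textbf{98} (1973), 480--497.

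\bibitem{Cioffi}
F.~Cioffi, \emph{The range of all regularities for polynomial ideals with a given Hilbert function}, arXiv preprint, January 2019.

\bibitem{Del}
P.~Deligne, \emph{Th\'eorie de Hodge, III}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{44} (1974), 5--77.

\bibitem{FPS}
G.~Farkas, R.~Pandharipande, and A.~Sammartano, \emph{Irrational components of the Hilbert schemes of points}, arXiv preprint, 2024.

\bibitem{Got}
G.~Gotzmann, \emph{Einfacher Zusammenhang der Hilbertschemata von Kurven im komplex-projektiven Raum}, Invent. Math. \textbf{99} (1990), 655--675.

\bibitem{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{28} (1966).

\bibitem{HS}
M.~Haiman and B.~Sturmfels, \emph{Multigraded Hilbert schemes}, J. Algebraic Geom. \textbf{13} (2004), 725--769.

\bibitem{Har}
R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{29} (1966), 5--48.

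\bibitem{Hor}
G.~Horrocks, \emph{Fixed point schemes of additive group actions}, Topology \textbf{8} (1969), 233--242.

\bibitem{Mac}
D.~Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. \textbf{129} (2001), 1609--1615.

\bibitem{Mall}
D.~Mall, \emph{Connectedness of Hilbert function strata and other connectedness results}, J. Pure Appl. Algebra \textbf{150} (2000), 175--205.

\bibitem{Pardue}
K.~Pardue, \emph{Deformations of graded modules and connected loci on the Hilbert scheme}, The Curves Seminar at Queen's, Vol.~XI, Queen's Papers in Pure and Appl. Math. \textbf{105} (1997), 131--149.

\bibitem{PS}
I.~Peeva and M.~Stillman, \emph{Connectedness of Hilbert schemes}, J. Algebraic Geom. \textbf{14} (2005), 193--211.

\bibitem{Reeves}
A.~Reeves, \emph{The radius of the Hilbert scheme}, J. Algebraic Geom. \textbf{4} (1995), 639--657.

\bibitem{Ros}
M.~Rosenlicht, \emph{A remark on quotient spaces}, An. Acad. Brasil. Ci. \textbf{35} (1963), 487--489.

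\bibitem{Santos}
F.~Santos, \emph{Non-connected toric Hilbert schemes}, Math. Ann. \textbf{332} (2005), 645--665.

\bibitem{Vakil}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
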